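\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\n}{{\mathbf n}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\DC}{{\rm DC}}

\begin{document}
\title[Universality of the H\"older exponent $1/2$]{Universality of the H\"older exponent $1/2$ for the integrated density of states of quasi-periodic operators on $\ell^2(\Z^d)$}
\author{Claude}
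\date{Autonomous unpublished manuscript}

\begin{abstract}
For the quasi-periodic Schr\"odinger operator on $\ell^2(\Z^d)$ with any non-constant trigonometric polynomial potential at large coupling, we show that for almost every Diophantine frequency the integrated density of states is $\frac12$-H\"older continuous and has a density in $L^p$ for all $p<2$. The exponent is optimal. Thus the typical regularity does not depend on the degree, the level sets or the critical points of the potential. The result extends to long-range operators, and for every Diophantine frequency we reach the endpoint exponent left open by Ge, You and Zhao. The main step is the elimination of triple resonances at all energies simultaneously, along an almost reducibility scheme which is holomorphic in both the energy and the frequency.
\end{abstract}
\maketitle

\section{Introduction}
Write $e(t)=e^{2\pi it}$. We study the operators
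\begin{equation}\label{op}
(L_\theta u)_n=\sum_{k\in\Z^d}\widehat V_ku_{n-k}+\lambda W(\theta+n\cdot\alpha)u_n,\qquad n\in\Z^d.
\end{equation}
Here $W(\theta)=\sum_{|k|\le m}\widehat W_ke(k\theta)$ is a real trigonometric polynomial of degree $m\ge1$, and $V(x)=\sum\widehat V_ke(k\cdot x)$ is real analytic on $\T^d$. The frequency belongs to
$$
\DC(\kappa,\tau)=\{\alpha\in\R^d:\ \|n\cdot\alpha\|\ge\kappa|n|^{-\tau}\text{ for all }n\in\Z^d\setminus\{0\}\},
$$
where $\kappa>0$, $\tau>d$, and $\|\cdot\|$ is the distance to $\Z$. Two examples should be kept in mind.

\noindent{\bf Example 1.} For $V=\sum_i2\cos2\pi x_i$, \eqref{op} is the Schr\"odinger operator $\Delta+\lambda W(\theta+n\cdot\alpha)$ on $\Z^d$.

\noindent{\bf Example 2.} Aubry duality turns \eqref{op} into the finite-range operator with $d$ frequencies
\begin{equation}\label{dual}
(\widehat L_xu)_n=\lambda\sum_{|k|\le m}\widehat W_ku_{n+k}+V(x+n\alpha)u_n,\qquad n\in\Z.
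\end{equation}
The operators \eqref{op} and \eqref{dual} share their integrated density of states (IDS),
$$
N(E)=\int_\T\langle\delta_0,\mathbf 1_{(-\infty,E]}(L_\theta)\delta_0\rangle\,d\theta .
$$

\subsection{The H\"older exponent of the IDS}
For small analytic potentials on $\Z$ and Diophantine frequencies, the IDS is $\frac12$-H\"older \cite{amor,aj}. The exponent is also $\frac12$ for the non-critical almost Mathieu operator \cite{aj} and for non-critical operators of Type I \cite{gj}.

For general large potentials, the known exponents deteriorate with the complexity of the potential. On $\Z$, Goldstein and Schlag proved H\"older continuity where the Lyapunov exponent is positive \cite{gs1}, and later obtained every exponent below $\frac1{2m}$ \cite{gs2}. You \cite{you} conjectured the exponent $\frac1{2\omega}$, where $\omega$ is Avila's acceleration \cite{avila}, and Han and Schlag \cite{hs} obtained every smaller one. On $\Z^d$, Ge, You and Zhao \cite{gyz} obtained $\frac1{2m_0}-\varepsilon$ for \eqref{op} with large $\lambda$, where $2m_0$ bounds the cardinality of the level sets of $W$. Bounds of the same type for large analytic potentials are due to Cao, Shi and Zhang \cite{csz} and to Li, Wang, You and Zhou \cite{lwyz}. Recently Ye and You \cite{yy} constructed, for each Diophantine $\alpha$ and each $m$, a large potential of degree $m$ on $\Z$, tuned to $\alpha$ and to the coupling, whose exponent at a spectral edge is $\frac1{2m}$.

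These are worst-case results. They leave open the question raised in \cite{gyz}: what is the modulus of continuity of the IDS for a given large potential? It was suggested there that the answer reflects the profile of the potential, and that the exponent $\frac12$ should usually fail. We show that for typical frequencies the opposite is true.

\begin{Theorem}\label{main}
Let $W$ be a non-constant real trigonometric polynomial. Assume that
\begin{itemize}
\item[(a)] $V$ is a non-constant trigonometric polynomial, or
\item[(b)] $V$ is real analytic and all critical points of $W$ on $\T$ are non-degenerate.
\end{itemize}
There is $\lambda_0=\lambda_0(V,W,\kappa,\tau)$ such that for every $\lambda\ge\lambda_0$ and Lebesgue almost every $\alpha\in\DC(\kappa,\tau)$, the IDS of \eqref{op} and \eqref{dual} satisfies
$$
|N(E)-N(E')|\le C(V,W,\lambda,\alpha)|E-E'|^{\frac12},\qquad E,E'\in\R .
$$
Moreover $N$ is absolutely continuous, and $N'\in L^p(\R)$ for every $p<2$.
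\end{Theorem}

The next theorem holds for every Diophantine frequency. Its first part settles the endpoint problem left open in \cite{gyz}. Its second part shows that Theorem \ref{main} is sharp.

\begin{Theorem}\label{all}
Let $V$ be real analytic, and suppose that for each $E\in\R$ the function $W-E$ has at most $2m_0$ zeros on $\T$, counted with multiplicity. There is $\lambda_0(V,W,\kappa,\tau)$ such that for all $\lambda\ge\lambda_0$ and all $\alpha\in\DC(\kappa,\tau)$:
\begin{enumerate}
\item $N$ is $\frac1{2m_0}$-H\"older and absolutely continuous, with $N'\in L^p$ for $p<\frac{2m_0}{2m_0-1}$;
\item $N$ is not H\"older of any order greater than $\frac12$, and $N'\notin L^p$ for $p>2$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{cor}
Consider the Schr\"odinger operator $\Delta+\lambda W(\theta+n\cdot\alpha)$ on $\Z^d$, with $W$ any non-constant real trigonometric polynomial and $\lambda\ge\lambda_0(d,W,\kappa,\tau)$. For almost every $\alpha\in\DC(\kappa,\tau)$, the H\"older exponent of the IDS is exactly $\frac12$. If $d=1$, the Lyapunov exponent is $\frac12$-H\"older in the energy as well, whatever the acceleration.
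\end{Corollary}

\begin{Remark}
In case (a) the potential may be very degenerate. For $W=(2-2\cos2\pi\theta)^m$ the IDS has exponent $\frac1{2m}$ when the hopping is absent. A weak hopping term restores the exponent $\frac12$ for almost every Diophantine frequency. This is consistent with \cite{yy}, where the potential is adjusted to each $(\alpha,\lambda)$.
\end{Remark}

\begin{Remark}
Absolute continuity of $N$ in this setting was proved in \cite{wxyz,lwyz}; see also \cite{gs2}. The new information on $N'$ is its integrability.
\end{Remark}

\begin{Remark}
As in \cite{gyz}, the results are perturbative and concern trigonometric polynomial potentials. We do not decide whether the null set of frequencies in Theorem \ref{main} is non-empty for a given $W$.
\end{Remark}

\subsection{Outline of the proofs}
We follow \cite{gyz} in passing to the cocycle of \eqref{dual}, conjugating it close to constant matrices $A_j$, and applying the Thouless formula. The regularity of $N$ is governed by the number of eigenvalues of $A_j$ that can collide near the unit circle. Collisions of two eigenvalues cannot be avoided, and they produce square roots. A collision of three means that
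$$
\theta_a-\theta_b\approx n_1\cdot\alpha,\qquad\theta_a-\theta_c\approx n_2\cdot\alpha
$$
for three eigenvalues $e(\theta_a),e(\theta_b),e(\theta_c)$ of the previous step. These are two conditions on one energy, so they should hold only for rare $\alpha$. Goldstein and Schlag \cite{gs3} eliminated triple resonances on $\Z$ after removing a small set of energies. We cannot remove any energy, and $n_1,n_2$ may be proportional and of comparable size. Four ingredients overcome this.

\begin{enumerate}
\item An almost reducibility scheme which is holomorphic in $(E,\alpha)$ and whose scales grow like a tower (Section \ref{skam}). Its mechanism comes from \cite{e01,hy,gyz}. The speed makes the loss of transversality at each step harmless.
\item An induction on resultants in the frequency (Section \ref{stri}). Carrying transversality of resultants through an iteration is an idea of Eliasson \cite{e97}, developed for double resonances in \cite{wxyz,csz}.
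\item Two algebraic facts which start the induction (Appendix). Three branches of $W^{-1}$ satisfy no affine relation with coefficients of sum zero, unless $W$ has a shorter period. The Rayleigh--Schr\"odinger series has no degenerate critical point that persists in $\alpha$.
\item A derivative bound for clusters of eigenvalues, which removes the loss $\varepsilon$ (Section \ref{sproof}).
\end{enumerate}

\section{Preliminaries}
On $\Z^d$ and on parameter spaces, $|\cdot|$ is the maximum norm. For matrix-valued functions on $\T^d$ we use the algebra norm $\|F\|_h=\sum_n\|\widehat F_n\|e^{2\pi h|n|}$. Fix $h>0$ with $\|V\|_h<\infty$, and put $M=2m$.

\subsection{The dual cocycle and the Thouless formula}
Put $\nu=\lambda^{-1}$ and $H_\theta=\nu L_\theta$. From now on $N$ and $\Sigma$ denote the IDS and the spectrum of $H_\theta$. In terms of $(u_{n+m-1},\dots,u_{n-m})^T$, the equation $\nu\widehat L_xu=Eu$ is given by the $GL(M,\C)$ cocycle $(\alpha,S_E)$, where
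\begin{equation}\label{S}
S_E(x)=A_0(E)+F_0(x).
\end{equation}
Here $A_0(E)$ is the companion matrix whose eigenvalues are the $e(\theta)$ with $W(\theta)=E$. The only non-zero entry of $F_0$ is $-\nu V(x)/\widehat W_m$, in position $(1,m)$.

Let $\Phi(E)$ be the sum of the $m$ largest Lyapunov exponents of $(\alpha,S_E)$. We use three facts from \cite{hp}. Aubry duality preserves the IDS and the spectrum. The cocycle is not uniformly hyperbolic if $E\in\Sigma$. Finally,
\begin{equation}\label{thou}
\Phi(E)=\int\ln|E-E'|\,dN(E')-\ln|\widehat W_m|,\qquad E\in\C .
\end{equation}
In particular, for $E\in\R$ and $\eta>0$,
\begin{equation}\label{NPhi}
N([E-\eta,E+\eta])\le\frac2{\ln2}\big(\Phi(E+i\eta)-\Phi(E)\big).
\end{equation}

\subsection{Roots and small values}
If two monic polynomials of degree at most $M$ have the same degree and bounded coefficients which differ by at most $\xi$, then their roots can be matched within $C\xi^{1/M}$. We use this without comment. We also need the estimates of Jensen and Cartan \cite{levin} and the Remez inequality for analytic functions \cite{brud}, in the following form.

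\begin{Lemma}\label{cartan}
Let $f$ be holomorphic on $\{w\in\C^q:|w-w_*|<r\}$. Assume $|f|\le1$ and $\sup_{|w-w_*|\le r/2}|f|\ge e^{-D}$, where $D\ge1$.
\begin{enumerate}
\item If $q=1$, then $f$ has at most $CD$ zeros in $|w-w_*|\le3r/4$. For $0<t<1/2$, we have $|f|\ge t^{CD}$ in this disc, outside a union of discs whose radii sum to at most $tr$.
\item If $w_*\in\R^q$, the set of real $w$ with $|w-w_*|\le r/2$ and $|f(w)|\le\gamma$ has measure at most $Cr^q\gamma^{c/D}$.
\end{enumerate}
The constants depend only on $q$.
\end{Lemma}

\subsection{Reductions and scales}
If $W(\theta)=\widetilde W(q\theta)$, we replace $(W,\alpha)$ by $(\widetilde W,q\alpha)$. This preserves the IDS, the hypotheses (with another $\kappa$) and null sets of frequencies. So we assume that \emph{the minimal period of $W$ is $1$}. Put $\cD=\DC(\kappa,\tau)\cap[0,1]^d$.

Fix $E_0\in\R$, and let $p_0$ be the number of zeros of $W-E_0$ on $\T$, with multiplicity. The non-real zeros come in conjugate pairs, and satisfy $|\Im\theta|\ge10b$ for some $b>0$. Choose $r_0\in(0,1)$ so small that for $|E-E_0|\le r_0$:
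\begin{itemize}
\item $\|A_0(E)\|\le r_0^{-1}$, and $W-E$ has $p_0$ zeros with $|\Im\theta|<b$, while the others have $|\Im\theta|>9b$;
\item each of these $p_0$ zeros $\theta$ is close to a real zero $\theta_*$ of $W-E_0$, and $|W'(\theta)|\ge c\|\theta-\theta_*\|^M$; if $\theta_*$ has multiplicity at most $2$, then also $|W'(\theta)|+|W''(\theta)|\ge c$.
\end{itemize}
By compactness it suffices to prove the theorems on $I=[E_0-r_0/8,E_0+r_0/8]$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $V,W,\kappa,\tau,E_0$.

Put $\ell_0=\frac12\ln\lambda$ and $\ell_{j+1}=\exp(\ell_j^{1/8})$. Define $\sigma=\frac1{4M}$, $D_{j+1}=\ell_j^{1/5}$, and
$$
\epsilon_j=e^{-\ell_j},\quad\gamma_j=e^{-\ell_j^{1/2}},\quad\rho_j=e^{-\ell_j^{1/3}},\quad s_{j+1}=e^{-\ell_j^{1/4}},\quad r_{j+1}=e^{-\ell_j^{1/6}},\quad\delta_j=e^{-\ell_j^{1/7}}.
$$
Then
\begin{equation}\label{scales}
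\epsilon_j\ll\gamma_j\ll\rho_j\ll s_{j+1}\ll e^{-D_{j+1}}\ll r_{j+1}\ll\delta_j\ll\ell_{j+1}^{-1}\ll r_j ,
\end{equation}
in the sense that each term is smaller than any prescribed power of the next one, for all $j$, once $\lambda$ is large. We use \eqref{scales} and $\ell_j=(\ln\ell_{j+1})^8$ throughout.

For $j\ge1$ fix an $r_j/16$-net of $I\times\cD$ with at most $r_j^{-C}$ points. A \emph{chain} is a sequence of points $w_j=(E_j,\alpha_j)$ of the successive nets with $|w_{j+1}-w_j|\le r_j/8$. We complete it by $w_0=(E_0,\alpha_1)$. There are at most $r_j^{-C}$ chains of length $j$. Each $w\in I\times\cD$ has an \emph{adapted} chain, meaning that $|w-w_j|\le r_j/16$ for all $j\ge1$. We choose it measurably in $w$. Given a chain, let
$$
\Omega_j=\{w=(E,\alpha)\in\C^{1+d}:|w-w_j|<r_j\},
$$
and let $t\Omega_j$ be the closed concentric polydisc of radius $tr_j$. Note that $\Omega_{j+1}\subset\frac14\Omega_j$.

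\section{A quantitative almost reducibility theorem with parameters}\label{skam}
We write the eigenvalues of an invertible matrix as $z=e(\theta)$ with $\theta\in\C/\Z$, and call both $z$ and $\theta$ \emph{roots} of its characteristic polynomial. Roots are listed with multiplicity.

\begin{Theorem}\label{kam}
Let $\lambda$ be large and fix a chain. There are matrices $A_j(w)$ and $F_j(x,w)$, starting from \eqref{S}, which are holomorphic in $w\in\Omega_j$, are determined by $w_0,\dots,w_j$, and satisfy $\|A_j\|\le r_j^{-1}$ and $\|F_j\|_{h/2}\le\epsilon_j$. With $P_j(z,w)=\det(z-A_j(w))$, the following hold.
\begin{enumerate}
\item If $\alpha$ is real, there is a trigonometric polynomial $B_j$ of degree at most $\ell_j^C$ with $\|B_j^{\pm1}\|_{C^0}\le r_j^{-1}$ and
$$
B_j(x+\alpha)^{-1}S_E(x)B_j(x)=A_j+F_j(x).
$$
\item On $\Omega_{j+1}$ we have $P_j=\prod_{k\in\mathcal K_j}P_j^k$, where $\mathcal K_j\subset\{k\in\Z^d:|k|\le\ell_{j+1}^C\}$. The factors are monic, non-constant and holomorphic in $w$. Roots $\theta$ of different factors are at least $\delta_j/2$ apart.
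\item For $w\in\Omega_{j+1}$, the roots of $P_j$ and $P_{j+1}$ can be labelled so that
\begin{equation}\label{match}
\|\theta_{j+1,a}-(\theta_{j,a}-k_a\cdot\alpha)\|\le\epsilon_j^\sigma,
\end{equation}
where $P_j^{k_a}$ is the factor containing $\theta_{j,a}$.
\item $P_j$ has $p_0$ roots with $|\Im\theta|<2b$, called \emph{central}. The others satisfy $8b<|\Im\theta|<C$, and half of them lie on each side of the real axis.
\end{enumerate}
\end{Theorem}

\begin{proof}
We carry the stronger bound $\|F_j\|_{h_j}\le\epsilon_j$, where $h_0=h$ and $h_{j+1}=h_j-1/\ell_j\ge h/2$. It holds for $j=0$ because $\epsilon_0=\nu^{1/2}$. Suppose that step $j$ is done, and write $A,F,\delta,\epsilon$ for $A_j,F_j,\delta_j,\epsilon_j$.

\medskip\noindent{\bf Step 1: Choice of the shifts.}
Work first at the point $w_{j+1}$. Join two labels $a,a'$ by an edge of a graph $\Gamma(K)$ if $\|\theta_a-\theta_{a'}-n\cdot\alpha\|\le\delta$ for some $|n|\le K$. The graph increases with $K$ and has fewer than $M^2$ edges. Hence $\Gamma(K)=\Gamma(K^3)$ for some $K=\ell_{j+1}^{3^i}$ with $0\le i\le M^2$.

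A spanning forest gives $k_a\in\Z^d$ with $|k_a|\le MK$ such that, in each component, the points $\theta_a-k_a\cdot\alpha$ are within $M\delta$ of one another. We claim that
\begin{equation}\label{nonres}
\|\theta_a-\theta_{a'}-n\cdot\alpha\|>\delta\qquad\text{if }|n|\le K^3,\ n\ne k_a-k_{a'} .
\end{equation}
Otherwise $a$ and $a'$ lie in one component, so that $\|(n-k_a+k_{a'})\cdot\alpha\|\le(M+1)\delta$. This contradicts $\alpha_{j+1}\in\cD$.

By (4) the coefficients of $P_j$ are bounded. On $\Omega_{j+1}$ the roots therefore move by at most $C(r_{j+1}/r_j)^{1/M}$, and $n\cdot\alpha$ moves by at most $dK^3r_{j+1}$. So \eqref{nonres} holds on $\Omega_{j+1}$ with $\delta/2$ in place of $\delta$. Taking $n=0$ and grouping the roots according to $k_a$, we obtain (2). The corresponding Riesz projections $\Pi_k(w)$ are holomorphic, and $\|\Pi_k\|\le\delta^{-C}$ by Cramer's rule.

\medskip\noindent{\bf Step 2: Removal of the non-resonant terms.}
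Let $\mathcal P$ be the space of matrix trigonometric polynomials of degree at most $K^2$, and let $T$ be the truncation onto $\mathcal P$. The space $\mathcal P$ is the direct sum of the blocks $\{\Pi_kX\Pi_{k'}e(n\cdot x)\}$. Let $\mathcal P^{re}$ be the sum of the blocks with $n=k-k'$, and $\mathcal P^{nre}$ the sum of the others.

The operator $\mathcal LY=Y(\cdot+\alpha)A-AY$ preserves each block. On a block it has norm at most $C/r_j$, and its eigenvalues are $e(\theta_{a'}+n\cdot\alpha)-e(\theta_a)$ with $k_a=k$, $k_{a'}=k'$. On non-resonant blocks these have modulus at least $c\delta$. Hence $(Y,G)\mapsto\mathcal LY+G$ is an isomorphism from $\mathcal P^{nre}\times\mathcal P^{re}$ to $\mathcal P$. Its inverse is holomorphic in $w$ and has norm at most $\delta^{-C}$. Also $\|Y(\cdot+\alpha)\|_{h_j}\le2\|Y\|_{h_j}$ for $Y\in\mathcal P$. By the contraction principle, the equation
$$
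\mathcal LY+G=T\big(F+FY-Y(\cdot+\alpha)G\big)
$$
has a solution, holomorphic in $w$, with $\|Y\|_{h_j},\|G\|_{h_j}\le\epsilon^{2/3}$. Put $R=(1-T)(F+FY-Y(\cdot+\alpha)G)$. Then
$$
(A+F)(I+Y)=(I+Y(\cdot+\alpha))(A+G)+R,\qquad\|R\|_{h_{j+1}}\le e^{-K^2/\ell_j}.
$$

\medskip\noindent{\bf Step 3: Removal of the resonant terms.}
Put $Z(x)=\sum_k\Pi_ke(k\cdot x)$ and $B_{j+1}=B_j(I+Y)Z$, and define
$$
A_{j+1}=Z(x+\alpha)^{-1}(A+G(x))Z(x),\qquad F_{j+1}=Z(x+\alpha)^{-1}(I+Y(x+\alpha))^{-1}R(x)Z(x).
$$
Since $G\in\mathcal P^{re}$, the matrix $A_{j+1}$ is independent of $x$, and
$$
A_{j+1}=\sum_ke(-k\cdot\alpha)\Pi_kA+O(\delta^{-C}\epsilon^{2/3}).
$$
Thus $\|A_{j+1}\|\le\delta^{-C}\le r_{j+1}^{-1}$. The coefficients of $P_{j+1}$ are within $\epsilon^{1/2}$ of those of the monic polynomial with roots $e(\theta_a-k_a\cdot\alpha)$, which gives (3). Next,
$$
\|F_{j+1}\|_{h_{j+1}}\le\delta^{-C}e^{CK-K^2/\ell_j}\le e^{-K}\le\epsilon_{j+1},
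$$
and (1) is immediate. Finally, the imaginary parts of the roots change by at most $\epsilon_j^\sigma+\ell_{j+1}^Cr_{j+1}$. The sum of these numbers over $j$ is less than $b$, which gives (4).
\end{proof}

Let $\phi_j(w)$ be the sum of the $m$ largest of the numbers $\ln|z|$, where $z$ runs over the roots of $P_j$.

\begin{Corollary}\label{conseq}
Let $j\ge1$ and $(E,\alpha)\in\Omega_j$, with $\alpha$ real.
\begin{enumerate}
\item If $\alpha\in\cD$, then $|\Phi(E)-\phi_j(E,\alpha)|\le\epsilon_j^\sigma$. If also $E\in\Sigma$, then some root of $P_j$ has $|\Im\theta|\le\epsilon_j^\sigma$.
\item For each root $\theta$ of $P_j$ there is a unit vector $\psi\in\ell^2(\Z^d)$, supported in $|n|\le\ell_j^C$, such that $\|(H_\theta-E)\psi\|\le\epsilon_j^{1/2}$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(1) Bring $A_j$ unitarily to upper triangular form with $|z_1|\ge\dots\ge|z_M|$. Then conjugate by ${\rm diag}(1,t,\dots,t^{M-1})$ with $t=\epsilon_j^{1/M}$. The cocycle becomes ${\rm diag}(z_a)$ plus an error of norm at most $\zeta=Ct/r_j$.

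Suppose $q=M$ or $|z_q|\ge|z_{q+1}|+10\zeta$, and split $u=(u_+,u_-)\in\C^q\times\C^{M-q}$. The cone $|u_-|\le|u_+|$ is invariant, and in it $|u_+|$ is multiplied at each step by at least $|z_q|-2\zeta$. So the $q$-th Lyapunov exponent is at least $\ln(|z_q|-2\zeta)$. Taking the least such $q\ge a$, we see that the $a$-th exponent is at least $\ln|z_a|-C\zeta$. The inverse cocycle gives the opposite bound. If all roots satisfy $||z_a|-1|>10\zeta$, the same cones show uniform hyperbolicity, so $E\notin\Sigma$.

(2) Let $z=e(\theta)$, $A_jv=zv$ with $|v|=1$, and $U=B_jv$. Then $|U(x)|\ge r_j$ and
$$
S_E(x)U(x)=zU(x+\alpha)+O(\epsilon_j/r_j).
$$
Let $u$ be the $m$-th component of $U$. The last $M-1$ rows show that, up to $O(\epsilon_j/r_j)$, the components of $U$ are $z^ku(x+k\alpha)$ for $k=m-1,\dots,-m$. Hence $\|u\|_{L^2}\ge cr_j$, and the first row gives
$$
\sum_k\widehat W_kz^ku(x+k\alpha)+(\nu V(x)-E)u(x)=O(\epsilon_j/r_j).
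$$
Take for $\psi$ the normalized sequence of Fourier coefficients of $u$.
\end{proof}

\section{Elimination of triple resonances}\label{stri}
In this section the labels $a,a',a''$ always refer to distinct central roots of $P_j$. Symmetric polynomials in the central roots are holomorphic on $\Omega_j$, by Theorem \ref{kam}(4).

\subsection{Transversality in the energy}
Assume $p_0\ge2$. For $n\in\Z^d$ put
$$
X_j(w,n)=\prod_{(a,a')}\big(e(\theta_a)-e(\theta_{a'}+n\cdot\alpha)\big).
$$
If $|\Im\alpha|\le(1+|n|)^{-1}$, then $|X_j|\le C$. Moreover, with $\xi_j(w,n)=\min\|\theta_a-\theta_{a'}-n\cdot\alpha\|$,
\begin{equation}\label{Xxi}
c\,\xi_j^{M^2}\le|X_j|\le C\xi_j .
\end{equation}

\begin{Lemma}\label{double}
There is a constant $D_0$ such that for all $j\ge0$, all $n$, and all real $\alpha$ with $|\alpha-\alpha_j|<r_j$,
$$
\sup_{|E-E_j|\le r_j/2}|X_j(E,\alpha,n)|\ge e^{-D_j}.
$$
\end{Lemma}

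\begin{proof}
For $j=0$, Lemma \ref{branches} shows that no difference $\theta_a-\theta_{a'}$ is constant in $E$. So $X_0$ does not vanish identically in $E$, for any value of $n\cdot\alpha\in\T$. Compactness of $\T$ gives $D_0$.

Assume the statement for $j$. Apply Lemma \ref{cartan}(1), with $t=r_{j+1}^2$, to the at most $M^2$ functions $X_j(\cdot,\alpha,n+k-k')$, $k,k'\in\mathcal K_j$. We find $E$ with $|E-E_{j+1}|\le r_{j+1}/2$ at which all of them have modulus at least $r_{j+1}^{CD_j}$. Since $D_j\le(\ln\ell_j)^2$, this number is much larger than $\epsilon_j^\sigma$. By \eqref{match} and \eqref{Xxi},
$$
|X_{j+1}(E,\alpha,n)|\ge r_{j+1}^{C(\ln\ell_j)^2}\ge e^{-D_{j+1}}.\qedhere
$$
\end{proof}

\subsection{Resonant frequencies}
For the rest of this section assume $p_0\ge3$, and that (a) or (b) of Theorem \ref{main} holds. For $\n=(n_1,n_2)\in\Z^{2d}$ put $[\n]=1+|\n|$ and
$$
\Delta_j(w,\n)=\min_{(a,a',a'')}\Big(\|\theta_a-\theta_{a'}-n_1\cdot\alpha\|+\|\theta_a-\theta_{a''}-n_2\cdot\alpha\|\Big).
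$$
Let $\mathcal T_j(\n)$ be the set of the at most $M^3$ vectors $(n_1+k-k',\,n_2+k-k'')$ with $k,k',k''\in\mathcal K_j$. For $\n'\in\mathcal T_j(\n)$ we have $\ell_{j+1}^{-C}\le[\n']/[\n]\le\ell_{j+1}^C$. By \eqref{match},
\begin{equation}\label{transfer}
\Delta_{j+1}(w,\n)\ge\min_{\n'\in\mathcal T_j(\n)}\Delta_j(w,\n')-4\epsilon_j^\sigma,\qquad w\in\Omega_{j+1}.
\end{equation}
Define
$$
\cB_j(\n)=\big\{\alpha\in\R^d:\ \Delta_j(E,\alpha,\n)\le\gamma_j\text{ for some }E\in\C\text{ with }(E,\alpha)\in\tfrac14\Omega_j\big\}.
$$

\begin{Proposition}\label{triple}
For every chain, every $j\ge1$, every $\n$, and every real cube $Q$ of side $[\n]^{-1}$,
\begin{equation}\label{Bj}
|\cB_j(\n)\cap Q|\le\rho_j|Q| .
\end{equation}
\end{Proposition}

We first prove two lemmas on the initial step.

\begin{Lemma}\label{base}
The bound \eqref{Bj} holds for $j=0$ and $\n\ne0$. In case {\rm(b)}, $\cB_0(0)=\emptyset$.
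\end{Lemma}

\begin{proof}
Three roots of $W-E$ within $\gamma_0$ of one another force $|W'|+|W''|\le C\gamma_0$ at one of them. By the choice of $r_0$, this is impossible in case (b).

Let $z_1,z_2,z_3$ be distinct local branches of the roots of $P_0$, viewed as algebraic functions of $E$. By Lemma \ref{branches}, the pair $(z_1/z_2,z_1/z_3)$ is non-constant. So it parametrizes an irreducible curve $\{f=0\}$ in $(\C^*)^2$.

We claim that $f(e(u),e(v))$ does not vanish identically on any real line. If it did, two monomials of $f$ would have the same frequency along the line. The line would then have a primitive integer direction $(p,q)$. Its image is Zariski dense in an irreducible curve $x^qy^{-p}={\rm const}$, which must be $\{f=0\}$. So $z_1^{q-p}z_2^{-q}z_3^{p}$ would be constant, contrary to Lemma \ref{branches}.

Let $g(u,v)$ be the product of the functions $f(e(u),e(v))$ over all triples of branches. By analytic continuation, $g(\theta_a-\theta_{a'},\theta_a-\theta_{a''})=0$ for all $E$. By compactness and Lemma \ref{cartan}(2),
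$$
\big|\{|t|\le1:\ |g(u_0+tp,v_0+tq)|\le\gamma\}\big|\le C\gamma^c,
$$
uniformly in real $u_0,v_0,p,q$ with $\max(|p|,|q|)=1$. If $\alpha\in\cB_0(\n)$, then $|g(n_1\cdot\alpha,n_2\cdot\alpha)|\le C\gamma_0$. Vary a coordinate of $\alpha$ in which $|\n|$ is attained, and use Fubini's theorem. This gives $|\cB_0(\n)\cap Q|\le C\gamma_0^c|Q|\le\rho_0|Q|$.
\end{proof}

The second lemma treats degenerate critical points.

\begin{Lemma}\label{degenerate}
Assume {\rm(a)}. There are a constant $J$ and a set $\mathcal X\subset\R^d$, of measure at most $\gamma_0^c$ in each unit cube, with the following property. Let $\alpha\in\R^d\setminus\mathcal X$ and $(E_*,\alpha)\in\frac12\Omega_1$. Suppose that three central roots of $P_0(\cdot,E_*)$ are within $5\epsilon_0^\sigma$ of one another. Then the three roots of $P_1$ matched to them by \eqref{match} are not within $\nu^J$ of one another.
\end{Lemma}

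\begin{proof}
Put $c_0=\sigma/(4M)$. By the choice of $r_0$, the three roots lie within $\frac12\nu^{c_0}$ of a real zero $\theta_*$ of $W-E_0$ of multiplicity $p\ge3$. Also $|E_*-E_0|\le C\nu^{c_0}$. There are finitely many possible $\theta_*$, and we treat each separately.

Let $\cE(t)$ and $\varphi(t)$ be the formal eigenvalue and left eigenvector of $H_{\theta_*+t}$ described in the Appendix. Lemma \ref{formal} gives an identity
\begin{equation}\label{bezout}
f_1\,\partial_t\cE+f_2\,\partial_t^2\cE=\nu^q ,
\end{equation}
where $f_1,f_2$ are power series in $(t,\nu)$ whose coefficients are quotients of trigonometric polynomials in $\alpha$. Fix an integer $J\ge(q+4)/c_0$. Let $\cE^J,\varphi^J$ be the truncations at order $\nu^J$, and $f_1^J,f_2^J$ the truncations at total degree $J$. Let $\mathfrak q(\alpha)$ be a common denominator for $f_1^J$ and $f_2^J$.

Let $\mathcal X$ be the set of $\alpha$ for which one of the following fails:
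\begin{equation}\label{goodalpha}
|\mathfrak q(\alpha)|\ge\gamma_0,\qquad\|\theta_*-\theta'-n\cdot\alpha\|\ge\gamma_0\quad\text{for }0<|n|\le\ell_1^{C_1}.
\end{equation}
Here $\theta'$ runs over the real zeros of $W-E_0$. The constant $C_1$ exceeds all exponents of $\ell_1$ in Theorem \ref{kam} and Corollary \ref{conseq} by one. The measure of $\mathcal X$ is as stated. Fix $\alpha\notin\mathcal X$.

\medskip\noindent{\bf Step 1: The cluster.}
Put $\omega=\gamma_0^{2M}$ and let $|E-E_0|\le\omega$. Then $(E,\alpha)\in\Omega_1$. The $p$ roots of $P_0$ near $\theta_*$ are within $C\omega^{1/p}\le C\gamma_0^2$ of $\theta_*$, so they belong to one factor $P_0^k$. Write the roots of $P_1$ matched to them as
$$
\theta_*+t_a-k\cdot\alpha,\qquad a=1,\dots,p .
$$
Then $|t_a|\le C_2\omega^{1/p}$. By \eqref{goodalpha}, all other roots of $P_1$ are at distance at least $\gamma_0/2$ from $\theta_*-k\cdot\alpha$. Hence $\prod(t-t_a)$ is holomorphic in $E$. On the circle $|E-E_0|=\omega$, the $t_a$ are at least $\omega$ apart.

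\medskip\noindent{\bf Step 2: Comparison with the formal eigenvalue.}
On the disc $|t|\le2C_2\omega^{1/p}$ we have $|W(\theta_*+t)-E_0|\le C\omega$, while \eqref{goodalpha} gives
\begin{equation}\label{denom}
|W(\theta_*+t+n\cdot\alpha)-E_0|\ge c\gamma_0^M,\qquad0<|n|\le\ell_1^{C_1}.
\end{equation}
So all terms of $\cE^J$ and $\varphi^J$ are holomorphic on this disc, with coefficients bounded by $\gamma_0^{-C}$. Moreover
$$
\varphi^J=\delta_0+O(\nu^{1/2}),\qquad(\varphi^J)^T(H_{\theta_*+t}-\cE^J(t))=O(\nu^{J+1}\gamma_0^{-C}).
$$
Here $\delta_0$ denotes the unit vector at the origin. Corollary \ref{conseq}(2) and a translation by $k$ give a unit vector $\psi$, supported in $|n|\le\ell_1^{C_1}$, with $\|(H_{\theta_*+t_a}-E)\psi\|\le\epsilon_1^{1/2}$. By \eqref{denom}, $\|\psi-\psi_0\delta_0\|\le\nu^{1/2}$. Pairing $\varphi^J$ with $\psi$, we get
$$
|\cE^J(t_a)-E|\le\nu^J,\qquad a=1,\dots,p .
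$$

Let $\mathcal R(t,E)$ be the remainder of $\cE^J(t)-E$ on division by $\prod(t-t_a)$. Its coefficients are holomorphic in $E$. On $|E-E_0|=\omega$ they are $O(\nu^{J-1})$, by Lagrange interpolation. By the maximum principle, the same bound holds at $E_*$. Thus, at $E_*$, the first and second divided differences of $\cE^J$ at the $t_a$ are $O(\nu^{J-1})$.

\medskip\noindent{\bf Step 3: Conclusion.}
Suppose that the three $t_a$ in the statement are within $\nu^J$ of one another, and let $t$ be one of them. Then $|t|\le\nu^{c_0}$ and
$$
|\partial_t\cE^J(t)|+|\partial_t^2\cE^J(t)|\le\nu^{J-2}.
$$
By \eqref{bezout}, the Taylor expansion of $f_1^J\partial_t\cE^J+f_2^J\partial_t^2\cE^J-\nu^q$ in $(t,\nu)$ has no terms of total degree at most $J$. Cauchy's estimates therefore give
$$
\nu^q\le\gamma_0^{-C}\big(\nu^{J-2}+\nu^{c_0J}\big).
$$
This is false for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{triple}]
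We prove \eqref{Bj} at level $j+1$. If $j\ge1$ we assume it at level $j$, and if $j=0$ we use the two lemmas. Write $r,s,D,\gamma$ for $r_{j+1},s_{j+1},D_{j+1},\gamma_{j+1}$. Fix $\n$ and $\alpha_*\in\cB_{j+1}(\n)$, and put
$$
\mathcal U=\{\alpha\in\C^d:|\alpha-\alpha_*|<s/[\n]\},\qquad Q_*=\{\alpha\in\R^d:|\alpha-\alpha_*|\le s/(2[\n])\}.
$$
It suffices to show $|\cB_{j+1}(\n)\cap Q_*|\le\rho_{j+1}^2|Q_*|$, because $\cB_{j+1}(\n)\cap Q$ is covered by $Cs^{-d}$ such cubes.

\medskip\noindent{\bf Step 1: One good frequency.}
We claim that there is $\alpha'\in Q_*$ such that
\begin{equation}\label{onegood}
\Delta_{j+1}(E,\alpha',\n)\ge\epsilon_j^C\qquad\text{for all }|E-E_{j+1}|\le r/2 .
\end{equation}
If \eqref{Bj} holds at level $j$ for all $\n'\in\mathcal T_j(\n)$, then the sets $\cB_j(\n')$ meet $Q_*$ in total measure at most $\ell_{j+1}^C\rho_j[\n]^{-d}<|Q_*|$. Take $\alpha'$ outside them and use \eqref{transfer}.

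The remaining case is $j=0$, $0\in\mathcal T_0(\n)$, under hypothesis (a). Then $[\n]\le\ell_1^C$. So we can choose $\alpha'\in Q_*$ outside $\mathcal X$ and outside $\cB_0(\n')$ for all non-zero $\n'\in\mathcal T_0(\n)$. Suppose that a triple of roots of $P_1$ gives $\Delta_1(E,\alpha',\n)<\nu^J$. The matched roots of $P_0$ give a value at most $5\epsilon_0^\sigma$ for the corresponding $\n'$, which forces $\n'=0$. These roots are then within $5\epsilon_0^\sigma$ of one another. So they lie in one factor $P_0^k$, and $\n=\n'=0$. This contradicts Lemma \ref{degenerate}, and \eqref{onegood} follows.

\medskip\noindent{\bf Step 2: The double resonances.}
Put $f(E,\alpha)=X_{j+1}(E,\alpha,n_1)$. By Lemmas \ref{double} and \ref{cartan}(1), there is a circle centered at $E_{j+1}$, of radius between $r/3$ and $r/2$, on which $|f(\cdot,\alpha_*)|\ge2e^{-CD}$. For $\alpha\in\mathcal U$, Cauchy's estimate gives
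$$
|f(E,\alpha)-f(E,\alpha_*)|\le Cs/r .
$$
So $|f|\ge e^{-CD}$ on the circle for all $\alpha\in\mathcal U$. Consequently $f(\cdot,\alpha)$ has a constant number $p\le CD$ of zeros $e_1(\alpha),\dots,e_p(\alpha)$ inside it. By the minimum principle,
\begin{equation}\label{minprin}
|f(E,\alpha)|\ge e^{-CD}\prod_{i=1}^p|E-e_i(\alpha)|
\end{equation}
inside the circle. Since $\alpha_*\in\cB_{j+1}(\n)$, we have $p\ge1$.

\medskip\noindent{\bf Step 3: The resultant.}
With the central roots of $P_{j+1}$, define a polynomial in an auxiliary variable $u$:
$$
G(u;E,\alpha)=\prod_{(a,a',a'')}\Big(e(\theta_a)-e(\theta_{a'}+n_1\cdot\alpha)+u\big(e(\theta_a)-e(\theta_{a''}+n_2\cdot\alpha)\big)\Big).
$$
It is holomorphic in $(E,\alpha)$. For $\alpha\in\mathcal U$ and $|u|=1$ we have $|G|\le C$ and $|G|\le C\Delta_{j+1}$. Its Mahler measure in $u$ is at least $c\Delta_{j+1}^{M^3}$, because the Mahler measure of $x+uy$ is $\max(|x|,|y|)$. By \eqref{onegood} and the multiplicativity of the Mahler measure, we can fix $u$ with $|u|=1$ so that
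$$
R(\alpha)=\prod_{i=1}^pG(u;e_i(\alpha),\alpha)
$$
satisfies $|R(\alpha')|\ge\epsilon_j^{Cp}$. The function $R$ is holomorphic on $\mathcal U$ and bounded by $C^p$. So Lemma \ref{cartan}(2) applies to $C^{-p}R$, with $\ell_j^2$ in the role of $D$.

Now let $\alpha\in\cB_{j+1}(\n)\cap Q_*$, and let $E$ be a corresponding energy. Then $|f(E,\alpha)|+|G(u;E,\alpha)|\le C\gamma$. By \eqref{minprin}, some $e_i(\alpha)$ is within $(C\gamma e^{CD})^{1/p}$ of $E$. Cauchy's estimate in $E$ gives $|G(u;e_i(\alpha),\alpha)|\le\gamma^{c/D}$, and hence $C^{-p}|R(\alpha)|\le\gamma^{c/D}$. Therefore
$$
|\cB_{j+1}(\n)\cap Q_*|\le C\gamma^{c/(D\ell_j^2)}|Q_*|\le C\exp\Big(-\frac{\ell_{j+1}^{1/2}}{(\ln\ell_{j+1})^{24}}\Big)|Q_*|\le\rho_{j+1}^2|Q_*|.\qedhere
$$
\end{proof}

\section{Proof of the main theorems}\label{sproof}
Let $2\le\mu\le M$. We say that $\alpha\in\cD$ has property $(S_\mu)$ if there is $j_0$ such that the following holds for all $j>j_0$ and all chains:
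$$
\text{for }(E,\alpha)\in\Omega_j,\text{ at most $\mu$ central roots $\theta$ of $P_j$ lie in any disc of radius }\gamma_{j-1}/10 .
$$
We fix such an $\alpha$ and omit it from the notation. In this section the constants $C'$ may also depend on $\alpha$, $\lambda$ and the exponents $p,p'$ below. Put $\beta=\sigma/(4M)$.

\subsection{H\"older continuity}
\begin{Proposition}\label{holder}
If $\alpha$ has property $(S_\mu)$, then $|\Phi(E')-\Phi(E)|\le C'|E'-E|^{1/\mu}$ for all $E\in I$ and $E'\in\C$ with $|E'-E|\le1/C'$.
\end{Proposition}

\begin{proof}
Fix $E\in I$, and use the chain adapted to $(E,\alpha)$.

\medskip\noindent{\bf Step 1: The non-central roots.}
Write $\phi_j=\phi_j^++\phi_j^0$. Here $\phi_j^+$ is the sum of $\ln|z|$ over the non-central roots with $|z|>1$, and $\phi_j^0$ is the sum of the $p_0/2$ largest values of $\ln|z|$ over the central roots. The function $\phi_j^+$ is harmonic. By \eqref{match}, $|\phi_{j+1}^+-\phi_j^+|\le C\epsilon_j^\sigma$ on $|E'-E|<r_{j+1}/2$. So the gradients differ by at most $\epsilon_j^{\sigma/2}$ on the disc of half the radius. Summing over the steps, we find that $\phi_j^+$ is Lipschitz on $|E'-E|\le r_j/4$, uniformly in $j$.

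\medskip\noindent{\bf Step 2: Tight clusters.}
Let $j>j_0$. Call $z_0\in\C$ \emph{tight at level $j$} if $\mu$ central roots of $P_j(\cdot,E)$ lie within $\epsilon_{j-1}^\beta$ of $z_0$. By $(S_\mu)$, all other roots are then at distance at least $c\gamma_{j-1}$. So the monic factor $Q_j(z,E')$ formed by these $\mu$ roots extends holomorphically to $|E'-E|\le\gamma_{j-1}^{2M}$, with bounded coefficients. Let $\Lambda_j$ be the supremum of $|\partial_EQ_j(z_0,E)|$ over all tight $z_0$, or $0$ if there are none. We claim that
\begin{equation}\label{Lambda}
\sup_{j>j_0}\Lambda_j\le C'.
\end{equation}

Cauchy's estimate bounds $\Lambda_{j_0+1}$. Let $z_0$ be tight at level $j+1$, where $j>j_0$. Let $\widetilde P^k$ be the monic polynomial whose roots are those of $P_j^k$ multiplied by $e(-k\cdot\alpha)$. By \eqref{match}, exactly $\mu$ roots of $\prod_k\widetilde P^k$ lie within $2\epsilon_j^\beta$ of $z_0$, and the others are at distance at least $c\gamma_j$. These $\mu$ roots form a factor $\widetilde Q=\prod_k\widetilde Q^k$, where $\widetilde Q^k$ divides $\widetilde P^k$. Each $\widetilde Q^k$ is holomorphic and has bounded coefficients on $|E'-E|\le\gamma_j^{2M}$. On this disc $Q_{j+1}-\widetilde Q=O(\epsilon_j^\sigma)$, so
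$$
|\partial_EQ_{j+1}(z_0,E)-\partial_E\widetilde Q(z_0,E)|\le\epsilon_j^{\sigma/2}.
$$
There are two cases.

\noindent Case I: At least two of the $\widetilde Q^k$ are non-constant. By the product rule, each term of $\partial_E\widetilde Q(z_0,E)$ contains an undifferentiated factor of size $O(\epsilon_j^\beta)$. So $|\partial_E\widetilde Q(z_0,E)|\le C\epsilon_j^\beta\gamma_j^{-2M}\le1$.

\noindent Case II: $\widetilde Q=\widetilde Q^k$ for a single $k$. Then $e(k\cdot\alpha)z_0$ is tight at level $j$, and $\widetilde Q$ is obtained from the corresponding $Q_j$ by a rotation of $z$ independent of $E'$. So $|\partial_E\widetilde Q(z_0,E)|\le\Lambda_j$.

Thus $\Lambda_{j+1}\le\max(\Lambda_j,1)+\epsilon_j^{\sigma/2}$, which proves \eqref{Lambda}.

\medskip\noindent{\bf Step 3: Motion of the central roots.}
Let $\eta=|E'-E|$ be small, and choose $j>j_0$ with $\epsilon_j^\sigma\le\eta<\epsilon_{j-1}^\sigma$. Then $\gamma_{j-1}^{-1}=\eta^{-o(1)}$ as $\eta\to0$. Let $z$ be a central root of $P_j(\cdot,E'')$, where $|E''-E|\le\eta$. Let $d_1\le d_2\le\cdots$ be the distances from $z$ to the roots of $P_j(\cdot,E)$. We have $|P_j(z,E)|\le C\eta/r_j$, and $d_i\ge c\gamma_{j-1}$ for $i>\mu$. Hence
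\begin{equation}\label{crude}
d_1\cdots d_\mu\le\gamma_{j-1}^{-C}\eta .
\end{equation}

Suppose that $d_1\ge\eta^{1/\mu}$. Then \eqref{crude} gives $d_\mu\le\gamma_{j-1}^{-C}\eta^{1/\mu}\le\epsilon_{j-1}^\beta$. So $z$ is tight at level $j$, and it is a root of $Q_j(\cdot,E'')$. Taylor's formula and \eqref{Lambda} yield
$$
d_1^\mu\le|Q_j(z,E)|\le\Lambda_j\eta+C\gamma_{j-1}^{-4M}\eta^2\le C'\eta .
$$
So $d_1\le C'\eta^{1/\mu}$ in every case. Following the roots continuously along the segment from $E$ to $E'$, we can match the central roots at the two ends within $C'\eta^{1/\mu}$. Hence $|\phi_j^0(E')-\phi_j^0(E)|\le C'\eta^{1/\mu}$. Step 1 and Corollary \ref{conseq}(1) complete the proof.
\end{proof}

\subsection{Integrability of the density}
\begin{Proposition}\label{Lp}
Let $\alpha$ have property $(S_\mu)$, and let $1<p<\mu/(\mu-1)$. Then the function $E\mapsto N([E-\eta,E+\eta])$ has norm at most $C'\eta$ in $L^p(I)$, for all small $\eta$.
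\end{Proposition}

\begin{proof}
If $p_0=0$, this follows from Step 1 above. Otherwise fix $p<p'<\mu/(\mu-1)$. For $E\in I$ and $0\le y\le r_j/8$, use the chain adapted to $(E,\alpha)$, and let
$$
g_j(E,y)=\sum_{\text{central}}|\partial_Ez_{j,a}(E+iy)| .
$$
This is defined off the zeros of the discriminant $X_j(\cdot,0)$. By Lemmas \ref{double} and \ref{cartan}(1), each chain has at most $CD_j$ such zeros in $|E'-E_j|\le3r_j/4$.

Let $j>j_0$, and suppose the disc of radius $\varrho\le r_j/8$ about $E+iy$ contains none of these zeros. The central roots are holomorphic in this disc. By the argument giving \eqref{crude}, they move there by at most $\gamma_{j-1}^{-C}\varrho^{1/\mu}$. So $g_j\le\gamma_{j-1}^{-C}\varrho^{1/\mu-1}$. Summing over the zeros and the chains, we get
\begin{equation}\label{gp}
\|g_j(\cdot,y)\|_{L^{p'}(I)}\le C'\gamma_{j-1}^{-C}.
\end{equation}

Let $Z_j$ be the set of $E\in I$ with $|X_j(E+iy,0)|\le\epsilon_{j-1}^\beta$. By Lemmas \ref{double} and \ref{cartan}(1),
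$$
|Z_j|\le r_j^{-C}\epsilon_{j-1}^{c/D_j}\le\exp(-\ell_{j-1}^{2/3}).
$$
If $E\notin Z_j$, the central roots of $P_j$ stay $c\epsilon_{j-1}^\beta$ apart on the disc of radius $\epsilon_{j-1}^{\sigma/2}$ about $E+iy$. They are holomorphic there, and so are the rotated roots of $P_{j-1}$ matched to them. By \eqref{match} and Cauchy's estimate, $|g_j-g_{j-1}|\le C\epsilon_{j-1}^{\sigma/2}$ off $Z_j$. With \eqref{gp} and H\"older's inequality on $Z_j$,
$$
\|g_j(\cdot,y)\|_{L^p}\le\|g_{j-1}(\cdot,y)\|_{L^p}+C\epsilon_{j-1}^{\sigma/2}+C'|Z_j|^{\frac1p-\frac1{p'}}\gamma_{j-1}^{-C}.
$$
The increments are summable. Starting from \eqref{gp} at $j=j_0+1$, we obtain $\|g_j(\cdot,y)\|_{L^p}\le C'$ uniformly in $j$ and $y$.

For $\epsilon_j^\sigma\le\eta<\epsilon_{j-1}^\sigma$ and almost every $E\in I$, Corollary \ref{conseq}(1) and Step 1 of the previous proof give
$$
|\Phi(E+i\eta)-\Phi(E)|\le C\eta+C\int_0^\eta g_j(E,y)\,dy .
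$$
Minkowski's inequality and \eqref{NPhi} finish the proof.
\end{proof}

By \eqref{NPhi}, Proposition \ref{holder} shows that $N$ is $\frac1\mu$-H\"older on $I$. By weak compactness as $\eta\to0$, Proposition \ref{Lp} shows that $dN$ has a density in $L^p$ on the interior of $I$. The interiors of finitely many intervals $I$ cover $[\min W-1,\max W+1]$, which contains $\Sigma$. So it remains to check $(S_\mu)$ on each of them.

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}
If $p_0\le2$, every $\alpha\in\cD$ has property $(S_2)$. Let $p_0\ge3$. Let $\cB_j$ be the union of the sets $\cB_j(\n)\cap[0,1]^d$ over all chains of length $j$ and all $|\n|\le\ell_{j+1}^C$. Here $C$ is large enough to cover every $\mathcal T_j(0)$. By Proposition \ref{triple},
$$
|\cB_j|\le r_j^{-C}\ell_{j+1}^C\rho_j\le\rho_j^{1/2}.
$$
By the Borel--Cantelli lemma, almost every $\alpha\in\cD$ lies outside $\cB_j$ for all large $j$. For such $\alpha$ and $j$, \eqref{transfer} gives $\Delta_{j+1}(E,\alpha,0)\ge\gamma_j/2$, for every chain and all $(E,\alpha)\in\Omega_{j+1}$. So no three central roots of $P_{j+1}$ lie in a disc of radius $\gamma_j/10$. This is $(S_2)$, and Theorem \ref{main} follows.

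Corollary \ref{cor} follows from case (a) and Theorem \ref{all}(2). For $d=1$, the Lyapunov exponent of the Schr\"odinger operator at energy $\lambda E$ differs from $\Phi(E)$ by a constant, by the Thouless formula. So Proposition \ref{holder} applies to it. \qed

\subsection{Proof of Theorem \ref{all}}
Since $p_0\le2m_0$, every $\alpha\in\cD$ has property $(S_\mu)$ with $\mu=\min(2m_0,M)$. This gives (1).

For (2), let $E_+=\max\Sigma$, take the chain adapted to $(E_+,\alpha)$, and put $\eta=\epsilon_j^\sigma$. Corollary \ref{conseq} gives a real $\theta_0$ and a unit vector $\psi$, supported in $|n|\le\ell_j^C$, with $\|(H_{\theta_0}-E_+)\psi\|\le C\eta$. The function
$$
g(\theta)=\langle\psi,(E_+-H_\theta)\psi\rangle
$$
is non-negative on $\R$, and satisfies $|g''|\le C$ and $g(\theta_0)\le C\eta$. Hence $g\le C_3\eta$ for $|\theta-\theta_0|\le\sqrt\eta$. Let $\mathbf P_\theta$ be the spectral projection of $H_\theta$ on $[E_+-2C_3\eta,E_+]$. By Markov's inequality, $\|\mathbf P_\theta\psi\|^2\ge\frac12$ for these $\theta$. By covariance and the Cauchy--Schwarz inequality,
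$$
\sqrt\eta\le\int_\T\|\mathbf P_\theta\psi\|^2d\theta\le\|\psi\|_{\ell^1}^2\,N([E_+-2C_3\eta,E_+]).
$$
Since $\|\psi\|_{\ell^1}^2\le|\ln\eta|^C$, we have $N([E_+-2C_3\eta,E_+])\ge\eta^{1/2}|\ln\eta|^{-C}$ along a sequence $\eta\to0$. This excludes every H\"older exponent above $\frac12$, and therefore also $N'\in L^p$ for $p>2$. \qed

\section{Appendix}
We prove the two algebraic lemmas used in Section \ref{stri}. Recall that $W$ has minimal period $1$.

\begin{Lemma}\label{branches}
Let $z_i(E)$ be two or three distinct local branches of the solutions of $\sum_k\widehat W_kz^k=E$. Let $p_i$ be integers with $\sum p_i=0$. If $\prod z_i^{p_i}$ is constant, then all $p_i$ vanish.
\end{Lemma}

\begin{proof}
Put $y_i=z_i'/z_i$, so that $\sum p_iy_i=0$. Suppose that not all $p_i$ vanish. After relabelling, either $y_1=y_2$, or $y_1=sy_2+(1-s)y_3$ with $0<s<1$.

In the second case, continue the three branches to a neighborhood of $E=\infty$. There $m$ roots tend to $\infty$ and have $y\sim1/(mE)$. The other $m$ roots tend to $0$ and have $y\sim-1/(mE)$. The relation forces our three branches into the same group. Each group is a single Puiseux cycle, so
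$$
y_i=E^{-1}\sum_{k\ge0}c_k\omega_i^kE^{-k/m},\qquad\omega_i^m=1,
$$
with the same coefficients $c_k$. Whenever $c_k\ne0$ we get $\omega_1^k=s\omega_2^k+(1-s)\omega_3^k$. Strict convexity of the unit disc gives $\omega_1^k=\omega_2^k$. So $y_1=y_2$ in this case too.

Thus $z_1=e(t)z_2$ for a constant $t\notin\Z$, and $W(\theta+t)=W(\theta)$ identically. Comparing top coefficients shows that $t$ is real. This contradicts the minimality of the period.
\end{proof}

Now let $V$ be a non-constant real trigonometric polynomial. Let $\theta_*\in\T$ be a zero of $W-E_0$ of multiplicity at least $3$. Rayleigh--Schr\"odinger perturbation theory gives unique formal series
$$
\cE=\sum_{i\ge0}\nu^i\cE_i(t,\alpha),\qquad\varphi=\delta_0+\sum_{i\ge1}\nu^i\varphi_i(t,\alpha),\qquad\varphi^T(H_{\theta_*+t}-\cE)=0,
$$
where each $\varphi_i$ is finitely supported and vanishes at the origin. We have $\cE_0=W(\theta_*+t)$, $\cE_1=\widehat V_0$, and
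$$
\cE_2=\sum_{n\ne0}\frac{|\widehat V_n|^2}{W(\theta_*+t)-W(\theta_*+t+n\cdot\alpha)} .
$$
For $i\ge1$, $\cE_i$ and the entries of $\varphi_i$ are polynomials in the reciprocals of such denominators, with $0<|n|\le Ci$. Expanding in $t$, we regard $\cE$ as an element of $\K[[t,\nu]]$, where $\K$ is the field of quotients of trigonometric polynomials in $\alpha$.

\begin{Lemma}\label{formal}
The ideal of $\K[[t,\nu]]$ generated by $\partial_t\cE$ and $\partial_t^2\cE$ contains a power of $\nu$.
\end{Lemma}

\begin{proof}
The ring is a two-dimensional regular local ring. So it suffices to show that the two series have no common irreducible factor. Suppose that $g$ is one. Since $\partial_t\cE\ne0$ at $\nu=0$, we have $g(t,0)\ne0$. Hence $g$ divides neither $\nu$ nor $\partial_tg$; for the latter, compare the orders in $t$ at $\nu=0$. It follows that $g^2$ divides $\partial_t\cE$.

The derivations $\partial_{\alpha_i}$ act on $\K[[t,\nu]]$ coefficientwise. Therefore $g$ divides
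$$
\partial_{\alpha_i}\partial_t\cE=\nu^2\big(\partial_{\alpha_i}\partial_t\cE_2+O(\nu)\big).
$$
The bracket is thus not a unit, for any $i$. This means that $\partial_t\cE_2(0,\alpha)$ is independent of $\alpha$.

Put $Y(x)=1/(E_0-W(\theta_*+x))$. Since $W(\theta_*+t)=E_0+O(t^3)$,
$$
\partial_t^l\cE_2(0,\alpha)=\sum_{n\ne0}|\widehat V_n|^2\,Y^{(l)}(n\cdot\alpha),\qquad l=1,2 .
$$
Such a sum is independent of $\alpha$ only if the even part of $Y^{(l)}$ is constant. Indeed, put $\alpha=x\alpha^0$ with $\alpha^0$ real and rationally independent. In the Laurent expansion at $x=0$, the coefficient of $x^{2k}$ in $Y^{(l)}$ is multiplied by $\sum_{n\ne0}|\widehat V_n|^2(n\cdot\alpha^0)^{2k}>0$.

So the odd part of $Y$ is linear. Being periodic, it vanishes, and $W$ is even about $\theta_*$. The reflection $n\mapsto-n$ then carries $H_{\theta_*-t}$ to the transpose of $H_{\theta_*+t}$. The formal left and right eigenvalues coincide, so $\cE$ is even in $t$.

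Write $\partial_t\cE=tU$. The function $Y''$ is even and has a pole, so $\partial_t^2\cE_2(0,\alpha)$ does depend on $\alpha$. Hence, for some $i$, $\partial_{\alpha_i}U$ equals $\nu^2$ times a unit. On the other hand, $g^2$ divides $tU$. So either $t$ divides $U$, or $g^2$ divides $U$. Then $t$ or $g$ divides $\partial_{\alpha_i}U$, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{avila} A. Avila, Global theory of one-frequency Schr\"odinger operators, Acta Math. 215 (2015).
\bibitem{aj} A. Avila and S. Jitomirskaya, Almost localization and almost reducibility, J. Eur. Math. Soc. 12 (2010).
\bibitem{brud} A. Brudnyi, On local behavior of analytic functions, J. Funct. Anal. 169 (1999).
\bibitem{csz} H. Cao, Y. Shi and Z. Zhang, Anderson localization and H\"older continuity of the integrated density of states for analytic quasiperiodic Schr\"odinger operators, arXiv:2603.07180.
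\bibitem{e97} L. H. Eliasson, Discrete one-dimensional quasi-periodic Schr\"odinger operators with pure point spectrum, Acta Math. 179 (1997).
\bibitem{e01} L. H. Eliasson, Almost reducibility of linear quasi-periodic systems, Proc. Sympos. Pure Math. 69 (2001).
\bibitem{gj} L. Ge and S. Jitomirskaya, Hidden subcriticality, symplectic structure, and universality of sharp arithmetic spectral results for type I operators, preprint (2024).
\bibitem{gyz} L. Ge, J. You and X. Zhao, H\"older regularity of the integrated density of states for quasi-periodic long-range operators on $\ell^2(\Z^d)$, Comm. Math. Phys. 392 (2022); arXiv:2009.08004.
\bibitem{gs1} M. Goldstein and W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, Ann. of Math. 154 (2001).
\bibitem{gs2} M. Goldstein and W. Schlag, Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues, Geom. Funct. Anal. 18 (2008).
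\bibitem{gs3} M. Goldstein and W. Schlag, On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations, Ann. of Math. 173 (2011).
\bibitem{amor} S. Hadj Amor, H\"older continuity of the rotation number for quasi-periodic co-cycles in $SL(2,\R)$, Comm. Math. Phys. 287 (2009).
\bibitem{hs} R. Han and W. Schlag, Avila's acceleration via zeros of determinants, and applications to Schr\"odinger cocycles, preprint (2022).
\bibitem{hp} A. Haro and J. Puig, A Thouless formula and Aubry duality for long-range Schr\"odinger skew-products, Nonlinearity 26 (2013).
\bibitem{hy} X. Hou and J. You, Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems, Invent. Math. 190 (2012).
\bibitem{levin} B. Ya. Levin, Lectures on Entire Functions, Amer. Math. Soc., 1996.
\bibitem{lwyz} X. Li, Z. Wang, J. You and Q. Zhou, Transfer operators, canonical center dynamics, and spectral applications for long-range operators, arXiv:2606.29154.
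\bibitem{wxyz} J. Wang, X. Xu, J. You and Q. Zhou, Absolute continuity of the integrated density of states in the localized regime, arXiv:2305.00457.
\bibitem{yy} J. Ye and J. You, Sharpness of the acceleration-dependent H\"older exponent for the integrated density of states, arXiv:2611.15014.
\bibitem{you} J. You, Quantitative almost reducibility and its applications, Proc. ICM 2018.
\end{thebibliography}
\end{document}
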